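\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\CU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\avg}{avg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Fourier Coefficients on Covers of Symplectic Groups]{The Optimal Bound for Fourier Coefficients of Automorphic Forms on Covers of Symplectic Groups}
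\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70, 22E55; Secondary 11F30, 22E50}
\keywords{Arthur Parameters, Fourier Coefficients, Covering Groups, Automorphic Descent}

\begin{abstract}
Consider the $r$-fold cover of $\Sp_{2n}$ over a number field, with $r\ge3$. For every nilpotent orbit of the dual group, we construct an irreducible automorphic representation which has this orbit as its Arthur $\SL_2$, and whose unique maximal Fourier coefficient is attached to the covering Barbasch--Vogan dual of the orbit. It is square-integrable when the orbit is distinguished. Thus the upper bound of Jiang and Liu, extended to covers, is attained in every degree $r\ge3$, in every rank and for every orbit.
\end{abstract}
\maketitle

\section{Introduction}

Rankin--Selberg integrals, theta liftings and automorphic descent all depend on knowing which Fourier coefficients of an automorphic representation vanish and which do not. Let $F$ be a number field with adele ring $\BA$, and let $G_n=\Sp_{2n}$. The Fourier coefficients on $G_n(\BA)$ are indexed by the symplectic partitions of $2n$, together with certain square classes (\cite[Section 2]{JL15}). For a space $\pi$ of automorphic forms, let $\mathfrak p^m(\pi)$ be the set of partitions which are maximal, in the dominance order, among those carrying a nonzero coefficient of $\pi$.

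A discrete Arthur parameter $\Psi$ of $G_n$ (\cite{Ar13}) determines, through its $\SL_2$, a partition $\ul p(\Psi)$ of $2n+1$. Write $\eta$ for the Barbasch--Vogan duality.

\begin{conj}[Jiang, \cite{J14}]\label{conj}
Let $\pi$ run over the automorphic $L^2$-packet of $\Psi$.
\begin{enumerate}
\item No element of $\mathfrak p^m(\pi)$ is larger than $\eta(\ul p(\Psi))$.
\item Every element of $\mathfrak p^m(\pi)$ is at most $\eta(\ul p(\Psi))$.
\item For some $\pi$, the partition $\eta(\ul p(\Psi))$ belongs to $\mathfrak p^m(\pi)$.
\end{enumerate}
\end{conj}

Part (1) is the main theorem of Jiang and Liu in \cite{JL16}, and they proved Part (2) in \cite{JL21}. Cases of Part (3) are found in \cite{GRS11} and \cite{Liu13}. This paper determines the optimal form of the bound on the higher covers of $G_n$.

Suppose that $F$ contains the $r$-th roots of unity, and put $k=r/\gcd(r,2)$. The dual group $G^\vee$ of the $r$-fold cover of $G_n$ is $\SO_{2n+1}(\BC)$ for odd $r$ and $\Sp_{2n}(\BC)$ for even $r$. Let $\ul p=[b_1b_2\cdots]$ be the partition of a homomorphism $\rho:\SL_2(\BC)\to G^\vee$. We say that an irreducible genuine representation $\pi$, realized in automorphic forms, is {\bf of type $\ul p$} if, at infinitely many places $v$, its Satake parameter is
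$$s_v\,\rho(\mathrm{diag}(q_v^{1/2},q_v^{-1/2}))$$
with $s_v$ semisimple and centralizing the image of $\rho$. For $r=1$, every member of the packet of $\Psi$ is of type $\ul p(\Psi)$. Put
$$g_s(\ul p)=\sum_i\max(b_i-s,0),$$
and let $\eta_r(\ul p)$ be the largest symplectic partition $[d_1d_2\cdots]$ of $2n$ such that
\begin{equation}\label{eta}
d_1+\cdots+d_t\le 2n+1-g_{tk}(\ul p)\qquad\text{for all }t\ge1.
\end{equation}
This restates the formula of Gao, Liu, Lo and Shahidi for their covering Barbasch--Vogan duality in type $C$ (\cite[Section 3.1]{GLLS}). In particular $\eta_1=\eta$. The upper bound takes the following form.

\begin{thm}\label{upper}
Let $r\ge1$. If $\pi$ is of type $\ul p$, then every element of $\mathfrak p^m(\pi)$ is at most $\eta_r(\ul p)$.
\end{thm}

For $r=1$ this gives Parts (1) and (2) of Conjecture \ref{conj}. Our main result is that on the higher covers the bound is attained for every $\ul p$.

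\begin{thm}\label{main}
Let $r\ge3$, let $F$ be any number field containing the $r$-th roots of unity, and let $\ul p$ be the partition of any nilpotent orbit of $G^\vee$. There is an irreducible unitary genuine automorphic representation $\Pi(\ul p)$ of the $r$-fold cover of $\Sp_{2n}(\BA)$, of type $\ul p$, such that
$$\mathfrak p^m(\Pi(\ul p))=\{\eta_r(\ul p)\}.$$
If the orbit is distinguished, $\Pi(\ul p)$ is a square-integrable residue of the Borel Eisenstein series.
\end{thm}

So the analogues of all three parts of Conjecture \ref{conj} hold on these covers for every discrete parameter $\boxplus_i(1,b_i)$. We produce one parameter for each $\ul p$. We do not treat Part (3) for parameters involving nontrivial quadratic characters or cusp forms on larger general linear groups.

Earlier global work on higher covers concerns mainly the principal orbit, for which $\Pi(\ul p)$ is a theta representation. For this orbit and odd $r$, the answer was conjectured by Friedberg and Ginzburg, who proved it in some cases (\cite{FG17}, \cite{FG20}). Leslie treated $r=4$ (\cite{Le}), and Cai treated theta representations of general linear groups (\cite{Cai}). Locally, the bound is conjectured in \cite{GLLS}. Karasiewicz, Okada and Wang compute the wave front sets of tame theta representations (\cite{KOW}), and Gao and Wang study the bound for Iwahori-spherical representations (\cite{GW}). Theorem \ref{upper} is close to this local work. We prove it directly, by following Jacquet modules along iterated descents in the spirit of \cite{JL16}.

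Theorem \ref{main} does not follow from results at tame places. Whittaker coefficients on covers are not Eulerian, and a place dividing $r$ could obstruct them.

The paper is organized as follows. Section 2 recalls descents and their constant terms, and Section 3 proves the vanishing results. Section 4 constructs $\Pi(\ul p)$. In Section 5, a signature argument shows that certain Langlands quotients are generic at every finite place. In Section 6, the functional equation on $\SL_2$ turns this into global genericity. Section 7 shows that the leading exponent of $\Pi(\ul p)$ survives each descent, and completes the proofs.

\section{Fourier--Jacobi Coefficients and Constant Terms}

\subsection{The covering groups}
We use Matsumoto's extension of $G_n$ by $\mu_{2k}$. A representation has {\bf degree $r$} if $\mu_{2k}$ acts by a fixed character of order $r$. Tensoring with a Weil representation $\omega_\psi$ preserves $k$ and changes $r$ into
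$$r'=2r\quad(r\text{ odd}),\qquad r'=r/2\quad(r\equiv2\bmod4),\qquad r'=r\quad(4\mid r).$$
We denote a group and its cover by the same letter. Unipotent subgroups and $G_n(F)$ lift canonically. Let $U$ be the standard maximal unipotent subgroup and $W$ the Weyl group, with longest element $w_0$.

Let $h_j(a)$ be Steinberg's lift of the coroot of $2e_j$. The $h_j$ generate commuting copies of a covering torus $T$ of rank one. In degree $r$ we have $h(a)h(b)=(a,b)h(ab)$, where $(\,,)$ is an $r$-th Hilbert symbol. The center of $T$ is the preimage of the $k$-th powers.

A {\bf base point} is an irreducible genuine representation $\iota$ of $T$, local or automorphic, on which every $h(a^r)$ acts trivially. It is determined by its central character, and in the global case it has multiplicity one (see \cite{KP}, \cite{GG}). Let $\gamma_\psi(a)$ be the Weil index of $\psi(ax^2)$. Let $\chi_\psi|\cdot|^{1/2}$ be the character of $T$ on the functional $\phi\mapsto\phi(0)$ of $\omega_\psi$. The global base points, and the additive characters $\psi$ that we call {\bf adapted} to them, are as follows.
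\begin{itemize}
\item If $r$ is odd, there is one base point $\iota^0$, and every $\psi$ is adapted.
\item If $r\equiv2\bmod4$, then $\iota=\iota^0\chi_\psi$ for some $\psi$, and this $\psi$ is adapted.
\item If $4\mid r$, then $h(a^k)$ acts by $(\beta,a)_2$ for some $\beta\in F^\times$, and $\psi$ is adapted if $\gamma_{\psi_v}(\beta)=1$ for all $v$.
\end{itemize}
Adapted characters exist in the last case too. There $-1$ is a square, so Weil indices are $\pm1$. Their average over the local square classes is positive, as the residue of \eqref{sweet} at $s=0$ shows. By Dirichlet's theorem we can rescale $\psi$ so that the condition holds at all places but one, and the product formula gives it at that place.

If $\psi$ is adapted to $\iota$, then $\iota'=\iota\ol\chi_\psi$ is a base point of degree $r'$. For $\lambda=(x_1,\dots,x_n)$, let $I(\lambda)$ be the principal series induced from $\otimes_j\iota|\cdot|^{x_j}$.

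\subsection{Descents}
An {\bf automorphic space} is a closed invariant space of genuine functions of uniform moderate growth on $G_n(F)\backslash G_n(\BA)$. We pass to closures without comment.

Let $n=j+m$, and embed $G_j$ on the first $j$ coordinates. Let $V_m$ be the unipotent radical of the stabilizer of the flag defined by $e_{j+1},\dots,e_n$. Integrating $\varphi$ over $V_m(F)\backslash V_m(\BA)$ against $\psi^{-1}$ and the theta function of $\phi\in\ol\omega_\psi$ gives the Fourier--Jacobi coefficient $\FJ_m(\varphi,\phi)$ (\cite[Chapter 3]{GRS11}). It is attached to $[(2m)1^{2j}]$, and is a function of degree $r'$ on $G_j(\BA)$. We call $\FJ_m$ the descent of depth $2m$, and use the same symbol for the local functor. Thus $\FJ_n$ is the $\psi$-Whittaker coefficient.

For a symplectic partition $\ul d$, let $\ul d^\flat$ be the sequence obtained by deleting the parts $1$ and replacing each remaining pair of odd parts $(2m+1,2m+1)$ by $(2m,2m+2)$.

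\begin{prop}[{\cite[Lemma 3.1, Propositions 3.2 and 3.3]{JL15}}]\label{composite}
A space has a nonzero coefficient attached to $\ul d$ if and only if its iterated descent of depths $\ul d^\flat$ is nonzero for some additive characters, taken mutually inverse on each pair $(2m,2m+2)$.
\end{prop}

These results are combined in this way in \cite[Sections 4 and 5]{JL16}. They are stated for $r\le2$. Their proofs consist of Fourier expansions, rational conjugations and root exchanges, which are unaffected by the cover (see \cite[Section 2.2]{FG18}).

\subsection{Constant terms}
Let $P_j$ be the standard parabolic subgroup with Levi subgroup $T^j\times G_{n-j}$. A component of a constant term along $P_j$ has {\bf exponent} $(\mu_1,\dots,\mu_j)$ if the center of $T^j$ acts on it as on $\delta_{P_j}^{1/2}\otimes_i\iota|\cdot|^{\mu_i}$, up to polynomials in the $\log|a_i|$. Its {\bf polynomial degree} is the degree of these polynomials.

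Let $n=j+m$ with $j,m\ge1$, and let $Y$ be the group of all $l=\prod_{j<i\le n}x_{e_i-e_1}(l_i)$. We write $g\varphi$ for a right translate.

\begin{lem}\label{ct}
The constant term of $\FJ_m(\varphi,\phi_1\otimes\phi_2)$ along $P_1$, at the identity, is
\begin{equation}\label{cteq}
\int_{Y(\BA)}\phi_1(l_n)\Big(\FJ_m((l\varphi)_{P_1},\phi_2)(1)+\sum_{a\in F^\times}\FJ_{m+1}(h_1(a)l\varphi,\phi_2)(1)\Big)dl.
\end{equation}
In the first term, exponents are increased by $\frac12$ and $\iota$ becomes $\iota'$. A component of this term vanishes for all data exactly when its integrand does. The second term decreases rapidly along $h_1(a)$ as $|a|\to\infty$.

At a finite place, the Jacquet module $\FJ_m(X)_{P_1}$ has a submodule consisting of the compactly supported genuine functions on $T$ with values in $\FJ_{m+1}(X)$. The quotient is $\ol\chi_\psi|\cdot|^{1/2}\FJ_m(X_{P_1})$.
\end{lem}

\begin{proof}
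This is the first case of \cite[Theorem 7.8]{GRS11}, and we recall the argument. Unfolding the theta function removes the root $e_n-e_1$ and produces the integral over $l_n$. Exchange $e_i-e_1$ with $e_1-e_{i+1}$ for $i=n-1,\dots,j+1$. We reach the group $V_{m+1}$ of the flag $e_1,e_{j+1},\dots,e_n$, without its first simple root. Expansion along that root gives \eqref{cteq}. Locally it gives the Bernstein--Zelevinsky filtration.

Moving $h_1(a)$ past the integral contributes $\ol\chi_\psi(a)|a|^{1/2-m}$, which is the stated shift. By the Dixmier--Malliavin lemma, applied one root at a time, the integral over $Y$ can be absorbed into $\varphi$. This gives the rapid decay. The vanishing criterion is \cite[Lemma 1]{FG18}.
\end{proof}

For $n=1$ we also use $\FJ_0$, multiplication by the theta function. Its constant term has the same form, with terms $\phi(0)\varphi_{P_1}(1)$ and $\sum_a\phi(a)\FJ_1(h(a)\varphi)$.

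Suppose that $\FJ_{m'}(\CV)=0$ for all $m'>m$. By iterating the lemma, the same is true of the constant terms of $\CV$. Moreover, the exponents of $\FJ_m(\CV)$ are the $\mu+\frac12$ for which the $\mu$-component of $\CV$ has nonzero $\FJ_m$, and polynomial degrees do not increase.

\section{Vanishing of Certain Fourier Coefficients}

Let $v\nmid2k$ be a finite place at which $\iota$ and $\psi$ are unramified, with uniformizer $\varpi$ and $q=q_v$. We work in the Bernstein block of the unramified principal series. The exponents of a module are the points in the support of its Borel Jacquet module.

The Satake coordinate of $\iota|\cdot|^x$ is $z=q^{-kx}$. By a {\bf letter} we mean $x$ modulo the relation $z\sim-z$, so letters do not depend on the base point. The {\bf word} of an exponent $(x_1,\dots,x_n)$ is
$$(x_1,\dots,x_n,-x_n,\dots,-x_1),$$
with a letter $0$ inserted at the center when $r$ is odd. A {\bf chain} is a subsequence of the form $x,x+\frac1k,x+\frac2k,\dots$.

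We write $g_s(X)\ge N$ if the word of every exponent of $X$ contains disjoint chains with $\sum(\text{length}-s)\ge N$. This is a Zariski closed condition on the exponent.

\begin{lem}\label{chains}
If $\pi_v$ is irreducible and spherical, with Satake parameter as in the definition of type $\ul p$, then $g_s(\pi_v)\ge g_s(\ul p)$.
\end{lem}

\begin{proof}
The Iwahori--Hecke algebra is that of the linear group with dual group $G^\vee$ (\cite[Section 15]{GG}). So the exponents of a spherical representation can be read from Macdonald's formula. In the following cases the $c$-function has no pole on the Weyl orbit and vanishes except at the antidominant point, so there is a single exponent:
\begin{enumerate}
\item[(i)] a segment on $\GL_b$;
\item[(ii)] $(q^e,\dots,q)$ on $G_e$ for odd $r$, and $\pm(q^{e-1/2},\dots,q^{1/2})$ on $G_e$ for even $r$;
\item[(iii)] $-(q^e,\dots,q,1)$ on $G_{e+1}$ for odd $r$.
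\end{enumerate}
If a spherical representation of a Levi subgroup has the Satake parameter of $\pi_v$, then the words of $\pi_v$ are shuffles of the words of its factors.

The Satake multiset is a union of segments of lengths $b_i$. We may treat each set $c^{\pm1}q^\BZ$ separately, since the chains found in different sets are disjoint. The central letter is used only for $q^\BZ$. Consider the segments of length greater than $s$. A pair of mutually inverse segments gives two chains by (i). Two self-inverse segments, of lengths $b$ and $b'$, can be recut into two mutually inverse segments of length $(b+b')/2$. This does not change $\sum(\text{length}-s)$.

At most one self-inverse segment remains. It gives a chain of the same length by (ii) or (iii). In case (iii), the extra eigenvalue $-1$ comes from a shorter segment, because the determinant is $1$. All unused eigenvalues are assigned to factors $\GL_1$.
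\end{proof}

Let $K_1$ be the hyperspecial subgroup whose simple root groups have entries in $\varpi^{-1}\CO_v$. Let $J$ be its pro-$p$ Iwahori subgroup containing $U\cap K_1$. Then $\psi$ defines a generic character of $J$.

For $X$ in our block, the map $X^{J,\psi}\to X_{U,\psi}$ is onto. Indeed, $X$ is a quotient of a representation induced from the Borel subgroup $B$. There the Jacquet integral is already onto on the functions supported on $Bw_0J$.

\begin{lem}\label{runs}
Let $\tau$ be irreducible in our block, with $\tau^{J,\psi}\ne0$. Some word of $\tau$ is a concatenation of $k$ runs with non-increasing real parts, with one exception: if $r\equiv2\bmod4$, the middle run may ascend from $-\frac1{2k}$ to $\frac1{2k}$ at its center.
\end{lem}

\begin{proof}
For the splitting over $K_1$, the restriction of $\iota$ to $\CO_v^\times$ is the sum of the $k$ characters $(\varpi,\cdot)^i$ with $i$ odd. They form $\lfloor k/2\rfloor$ inverse pairs, together with one self-inverse character when $k$ is odd.

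Thus $\tau$ contains the generic constituent of a principal series of $\Sp_{2n}(\mathbb F_q)$ built from these characters. Group equal characters together. This gives a Levi subgroup with $\lfloor k/2\rfloor$ general linear factors, and a symplectic factor if $k$ is odd. Jacquet modules are compatible with Harish-Chandra restriction (see \cite{GGK}). So the Jacquet module of $\tau$ has an irreducible subquotient each of whose factors contains the generic type built from a single character.

On such types the rank one intertwining integrals are those of the case $k=1$, since averaging over units kills the valuations prime to the relation $k\mid\mathrm{val}$, that is, all valuations not divisible by $k$. Hence the submodule of a reducible antidominant principal series of rank one does not contain the generic type. The only exception occurs for $r\equiv2\bmod4$, at one of the two points with letter $-\frac1{2k}$. Call this point $\sigma$; for $k=1$ it gives the even Weil representation.

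We may therefore reflect an exponent of a factor towards dominance in any simple root, except that we may not invert a final $\sigma$. We may also reflect whenever the rank one principal series is irreducible. This sorts the general linear factors.

In the symplectic factor, take a sorted exponent with maximal sum of real parts. Suppose it has entries of negative real part other than $\sigma$. The smallest of them can be moved to the end and inverted, contrary to maximality. Suppose next that it ends in $(\sigma,\sigma)$. The relevant constituent on $\Sp_4$ contains the generic type, so it occurs in the representation induced from the Steinberg constituent of $(\sigma^{-1},\sigma)$ on $\GL_2$. All exponents there begin with $\sigma^{-1}$, again contrary to maximality. So at most the last entry is negative, and the lemma follows.
\end{proof}

\begin{lem}\label{shrink}
If $g_{s+k}(X)\ge N$ and $m\ge1$, then the part $X'$ of $\FJ_m(X)$ in the unramified block satisfies $g_s(X')\ge N$.
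\end{lem}

\begin{proof}
By Lemma \ref{ct}, an exponent of $X'$ has a subsequence $(x_1+\frac12,\dots,x_e+\frac12)$ with $(x_1,\dots,x_e)$ in the support of $(X_{P_e})^{J,\psi}$. Finitely generated Hecke modules are finite over the center, and the conclusion is Zariski closed. So we may assume that $X_{P_e}$ has an irreducible subquotient with exponent $(x_1,\dots,x_e)$ on $T^e$, and with factor $\tau$ as in Lemma \ref{runs}.

Then $X$ has the word $(x_1,\dots,x_e,\omega,-x_e,\dots,-x_1)$, where $\omega$ is the word of that lemma. Take a chain of length $b>k$ with at most $k$ letters in $\omega$. Raise its initial part by $\frac12$ and lower its final part by $\frac12$. The two parts now meet or overlap, so they contain a chain of length $b-k$.

Only one of a family of disjoint chains can have $k+1$ letters in $\omega$. These letters are then $-\frac12,\dots,\frac12$, and $r'$ is odd. In this case the central letter $0$ of the new word joins the two parts, and we again get length $b-k$.
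\end{proof}

\begin{prop}\label{vanish}
Let $\pi$ be of type $\ul p$. If a $t$-fold descent of $\pi$, of positive depths, is a nonzero space on $G_N$, then $2N+1\ge g_{tk}(\ul p)$.
\end{prop}

\begin{proof}
The descent is nonzero on some pure tensor. Choose $v$, as in the definition of type $\ul p$, at which all the data are unramified. The images of the spherical vectors in the successive local descents are nonzero, and lie in the unramified blocks. So the last module has an exponent. Its word has at most $2N+1$ letters. By Lemmas \ref{chains} and \ref{shrink}, it has at least $g_{tk}(\ul p)$ letters.
\end{proof}

\section{Intertwining Operators and Residual Representations}

From now on $r\ge3$, so $F$ is totally imaginary. We normalize
$$\langle\lambda,e_i\pm e_j\rangle=k(x_i\pm x_j),\qquad\langle\lambda,2e_j\rangle=rx_j.$$

\subsection{Rank one}
Let $E=F_v$ be any non-archimedean completion. Let $V$ be the space of $\iota$, and write $\iota(a)$ for $\iota(h(a))$. For a function $f$ on $E^\times/E^{\times r}$, put
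$$\langle f(a)\rangle_s=\int f(a)|a|^{s}\psi(a)\frac{da}{|a|}.$$
This is a principal value, continued meromorphically, and $da$ is self-dual.

For a character $\eta$ of finite order, let $\Gamma(\eta,s)$ be the same integral of $\eta$. By Tate's theory, $\Gamma(\eta,s)\Gamma(\eta^{-1},1-s)=\eta(-1)$. The only real pole is at $\eta=1$, $s=0$, and it has positive residue. Also $\Gamma(1,s)>0$ for $0<s<1$.

Let $\avg$ denote the average over $E^\times/E^{\times r}$. Put $\eta_c=(c,\cdot)$ and $\Sigma=\avg_a\iota(a)$. The relation $\iota(a)\iota(b)=(a,b)\iota(ab)$ gives
\begin{equation}\label{sigma}
\iota(a)\Sigma=\Sigma\,\iota(a^{-1}),\qquad \Sigma^*\iota(a)=\avg_c\eta_c(-a)\iota(c).
\end{equation}
In particular $\Sigma^*\Sigma$ is a positive scalar.

For a simple root $\alpha$, let $M_\alpha:I(\lambda)\to I(s_\alpha\lambda)$ be the standard integral, followed by $\Sigma^*$ if $\alpha$ is long and by the flip of two factors of $V^{\otimes n}$ if $\alpha$ is short. Its residue on the wall is a scalar, because $\avg_a\iota(a)\otimes\iota(a)^{-1}$ is a positive multiple of the flip. We fix the phase of $M_\alpha$ by making this scalar positive.

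The Jacquet integral $\mathcal J$ identifies $I(\lambda)_{U,\psi}$ with $V^{\otimes n}$. By the Bruhat decomposition of $w_\alpha x_\alpha(t)w_\alpha$, the standard integral acts there by $\int h_\alpha(a)\psi(\pm a)\,da/|a|$. Conjugating $w_\alpha$ by $h_j(a)$ shows that $h_\alpha(a)=h_j(a)h_{j+1}(a)^{-1}$ for $\alpha=e_j-e_{j+1}$. Hence the long and short operators act by
\begin{equation}\label{KR}
K(x)=\avg_c\Gamma(\eta_c,x)\iota(c)\quad\text{and}\quad\mathrm{flip}\circ R(s),\qquad R(s)=\langle\iota(a)\otimes\iota(a)^{-1}\rangle_s,
\end{equation}
where $x=x_n$ and $s=x_j-x_{j+1}$. Sign conventions may replace $\psi$ by $\psi^{-1}$ here, which affects nothing below.

Put $c(u)=(1-q^{-1-u})/(1-q^{-u})$. For $4\nmid r$, the next lemma is in \cite[Theorem 5.7]{Sz}.

\begin{lem}\label{planch}
$M_\alpha(s_\alpha\lambda)M_\alpha(\lambda)$ is a positive constant times $c(u)c(-u)$, where $u=\langle\lambda,\alpha\rangle$.
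\end{lem}

\begin{proof}
It suffices to treat $\SL_2$, since a short root gives $\SL_2$ in degree $k$. The product is a scalar. It is the same for all base points, because they are conjugate under $\GL_2(E)$. Take $\psi$ unramified and average $K(-x)K(x)$ over the base points. Up to a positive constant, the scalar is
$$\sum_{\eta^r=1}\eta(-1)\Gamma(\eta,x)\Gamma(\eta^{-1},-x).$$
The $r$ unramified characters contribute
$$\frac rq+\frac{r^2(1-q^{-1})^2}{(1-q^{-rx})(1-q^{rx})}.$$
A character of conductor $j\ge1$ contributes $q^{-j}$. Let $n_j$ be the number of solutions of $a^r=1$ modulo $\varpi^j$. This is also the number of characters of $(\CO/\varpi^j)^\times$ of order dividing $r$. We have $\sum_jn_jq^{-j}=\int_\CO\mathrm{val}(a^r-1)\,da=r/(q-1)$. By partial summation, the ramified characters contribute $r(r-1)/q$. The total is $r^2c(rx)c(-rx)$.
\end{proof}

Let $N_\alpha$ be the positive multiple of $M_\alpha/c(u)$ which is the identity at $u=0$. Its only real pole is a simple one at $u=-1$. The operators $N_\alpha$ satisfy the Coxeter relations up to constants, and evaluation at $\lambda=0$ shows that these constants are $1$. We obtain a cocycle $N_w(\lambda)$. For real $\lambda$, the adjoint of $N_w(\lambda)$ is $N_{w^{-1}}(-w\lambda)$. At complex places the cover splits, and we normalize on the spherical vector.

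Let $\Lambda$ be the completed zeta function of $F$.

\begin{lem}\label{globalM}
The global operator on $\SL_2$ is $M(s)=\frac{\Lambda(rs)}{\Lambda(1+rs)}\otimes_vN_v(s)$. In particular $M(0)=-1$.
\end{lem}

\begin{proof}
By the Gindikin--Karpelevich formula and the functional equations, this holds up to sign. Let $S$ be a large finite set of places. As $s\to0$, the integral over $F_S$ of a section $f$ is asymptotic to a positive multiple of $s^{-|S|}\avg_{a\in F_S^\times/F_S^{\times r}}f(h(a))$.

The $S$-units are their own annihilator for the Hilbert symbol. Averaging first over them shows that the last average is a positive multiple of $f(1)$. Finally, $\zeta^S(rs)/\zeta^S(1+rs)$ is asymptotic to a negative multiple of $s^{|S|}$.
\end{proof}

\subsection{Comparison with a linear group}
Let $H$ be the split linear group over $E$ with dual group $G^\vee$. Let $N^H_w(\lambda)$ be the intertwining operators on the Iwahori-fixed vectors of its principal series with parameter $k\lambda$, normalized on the spherical vector. The next lemma also holds for general linear groups. Its proof follows Heiermann's construction of Hecke algebras (\cite{He}).

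\begin{lem}\label{transfer}
Let $\lambda_t$ be a real line lying in no hyperplane $\langle\lambda,\alpha\rangle=-1$ with $\alpha>0$. If $N^H_w(\lambda_t)$ is holomorphic at $t_0$, so is $N_w(\lambda_t)$. If two products of such values are equal for $H$, or have the same image, then the same holds for the cover.
\end{lem}

\begin{proof}
Let $A$ be the ring of functions holomorphic near the real points, and let $\mathcal P$ be the $A$-module of holomorphic sections of $I(\lambda)$. The $N_w$ define a semilinear action of $W$ on meromorphic sections. The operators $c(-\alpha)(s_\alpha-1)$ preserve $\mathcal P$. Indeed, the zero of $c$ cancels the pole of $N_\alpha$, and $s_\alpha-1$ vanishes on the wall. Together with $A$, these elements generate the analytic Iwahori--Hecke algebra $\mathbb H$ of $H$.

The corresponding module for $H$ is free of rank one over $\mathbb H$ (\cite{HKP}). Expand $w$ in an $A$-basis of $\mathbb H$, with meromorphic coefficients. By freeness, $N^H_w(\lambda_t)$ is holomorphic exactly when these coefficients are holomorphic along $w\lambda_t$. Its value is then a homomorphism $\BC_\lambda\otimes_A\mathbb H\to\BC_{w\lambda}\otimes_A\mathbb H$. The right exact functor $-\otimes_{\mathbb H}\mathcal P$ takes this homomorphism to $N_w(\lambda)$.
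\end{proof}

\subsection{The representations $\Pi(\ul p)$}
Choose real numbers $t_1,t_2,\dots$ such that no nontrivial rational combination of them is the ordinate of a zero of $\Lambda$, or a rational multiple of some $\pi/\log q_v$. A {\bf twisted segment} is a set
$$\Big\{\tfrac1k\big(i-\tfrac{b+1}2\big)+\sqrt{-1}\,t_j:\ 1\le i\le b\Big\}.$$

\begin{defn}
We call $\lambda$ {\bf admissible} if $\re x_1\ge\dots\ge\re x_n\ge0$, its real coordinates lie in $\frac1r+\frac1k\BZ$, and its other coordinates form, up to signs, twisted segments with distinct $t_j$.
\end{defn}

For admissible $\lambda$, the stabilizer of the local inducing data is generated by reflections, whose normalized operators are trivial. By the commuting algebra theorem (\cite{Lu}), $I(\lambda)$ is a standard module. So the image $L(\lambda)$ of $N_{w_0}(\lambda)$ is the unique irreducible submodule of $I(-\lambda)$ (\cite{BJ}).

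Write $\ul p$ as a union of pairs $[b_j^2]$ and a partition $\ul p'$ with distinct parts. Then $\ul p'$ is distinguished. Let $h'$ be its neutral element. Let $\lambda(\ul p)$ be an admissible conjugate of the sequence formed by $h'/2k$ and one twisted segment of length $b_j$ for each pair.

\begin{prop}\label{exist}
There is an irreducible unitary automorphic representation $\Pi(\ul p)$ of type $\ul p$, concentrated on the Borel subgroup, whose exponents lie in $W\lambda(\ul p)$ and include $-\lambda(\ul p)$. It is square-integrable if $\ul p=\ul p'$.
\end{prop}

For linear groups the distinguished case is due to M{\oe}glin (\cite{Mo}). The comparison with Macdonald's formula below follows the idea of \cite{DHO}.

\begin{proof}
Suppose that $\ul p=\ul p'$, and put $\lambda_0=\lambda(\ul p)$. All $\langle\lambda_0,\alpha\rangle$ are integers. Take a holomorphic section $f$ near $\lambda_0$ with $N_{w_0}f(\lambda_0)\ne0$. Average it over the stabilizer of $\lambda_0$, which does not change $f(\lambda_0)$. Extend it holomorphically near $W\lambda_0$ by $f(w\lambda)=N_w(\lambda)f(\lambda)$. Put
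$$d(\lambda)=\prod_{\alpha>0}(\langle\lambda,\alpha\rangle^2-1)\Lambda(1+\langle\lambda,\alpha\rangle).$$
By Lemma \ref{globalM}, the Eisenstein series $d(\lambda)E(f,\lambda)$ has constant term $\sum_wd(w\lambda)f(w\lambda)$.

Near $W\lambda_0$, the function $d$ is a unit times $\prod_{\alpha>0}c(-\langle\lambda,\alpha\rangle)$. So the sum is holomorphic at $\lambda_0$. Its value is the distribution in Macdonald's formula for $H$, applied to a unit times $f$. Its exponents are therefore among those of the spherical representation of $H$ with parameter $h'/2$. That representation is strongly negative (\cite[Theorem 5-8]{MT}). By \cite[I.4.10, I.4.11]{MW}, the Eisenstein series is holomorphic at $\lambda_0$, and its value is square-integrable.

Near $-\lambda_0$, the function $d$ is a unit divided by the product of the positive roots vanishing there. So the top coefficient of the component of exponent $-\lambda_0$ is a nonzero multiple of $f(-\lambda_0)$. We take an irreducible summand having this exponent.

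The same construction gives the discrete theta representations of $\GL_b$. For general $\ul p$, form the unitary Eisenstein series from $\Pi(\ul p')$ and the theta representations of the $\GL_{b_j}$, twisted by $|\det|^{\sqrt{-1}\,t_j}$. By the choice of the $t_j$, the operators for roots outside this Levi subgroup are invertible, and the terms of the constant term have disjoint exponents. One term contains $-\lambda(\ul p)$. We again take an irreducible summand.
\end{proof}

\subsection{A positivity property}
Put $\theta_j=\frac1r+\frac{j-1}k$ and $\lambda_n=(\theta_n,\dots,\theta_1)$. Put $\rho_b=\frac1k(\frac{b-1}2,\dots,\frac{1-b}2)$. The local theta representations $\Theta_n=L(\lambda_n)$ of $G_n$ and $\Theta^{\GL}_b=L(\rho_b)$ of $\GL_b$ are unitary by Proposition \ref{exist}. So the Hermitian forms defined by $N_{w_0}(\lambda_n)$ and $N_{w_0}(\rho_b)$ are semidefinite. We need their signs.

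\begin{lem}\label{positive}
These forms are positive semidefinite.
\end{lem}

\begin{proof}
We use ends of complementary series, as in \cite{Ta}. Consider one of the lines
\begin{align*}
\mu_t&=(\rho_b+\tfrac tk,\ \rho_b-\tfrac tk),& M&=\GL_b\times\GL_b\subset\GL_{2b},\\
\mu_t&=(\rho_b+\tfrac tk,\ \lambda_{n-1}),& M&=\GL_b\times G_{n-1},\qquad b=2k\theta_n.
\end{align*}
For the linear group, the representation induced from the corresponding character of $M$ is irreducible for $|t|<\frac12$ (\cite{Ta}, \cite{Ja}). By Lemma \ref{transfer}, $N_{w_0}(\mu_t)$ is holomorphic there, and equals $N_{w_0^M}(\mu_0)$ at $t=0$.

Write $w_0=w\,w_0^M$. Then $N_w$ is holomorphic on the image of $N_{w_0^M}(\mu_t)$. Its inverse is the same operator at $-t$. So the form $N_{w_0}(\mu_t)$ has constant rank on the vectors of each level, and is semidefinite with the sign of $N_{w_0^M}(\mu_0)$.

Let $\nu_t$ be the dominant conjugate of $\mu_t$. By the cocycle relation, $N_{w_0}(\nu_t)=X^*N_{w_0}(\mu_t)X$ for an intertwining operator $X$. By continuity, the nonzero form $N_{w_0}(\nu_{1/2})$ has the same sign.

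Now $\nu_{1/2}$ is conjugate to $(\rho_{b+1},\rho_{b-1})$ in the first case, and to $(\rho_{b-1},\lambda_n)$ in the second. In the same way, $N_{w_0}(\nu_{1/2})$ has the sign of the form induced from these data. The signs thus satisfy
$$(\epsilon^{\GL}_b)^2=\epsilon^{\GL}_{b+1}\epsilon^{\GL}_{b-1},\qquad\epsilon^{\GL}_b\epsilon_{n-1}=\epsilon^{\GL}_{b-1}\epsilon_n.$$
As $\epsilon_0^{\GL}=\epsilon_1^{\GL}=\epsilon_0=1$, they are all $1$.
\end{proof}

\section{Non-vanishing of Certain Twisted Jacquet Modules}

Here $v$ is any finite place, possibly dividing $r$, and $\psi$ is adapted to $\iota$.

\begin{thm}\label{localgen}
If $\lambda$ is admissible and $\re x_1<\frac12$, then $L(\lambda)$ is $\psi$-generic.
\end{thm}

Let $C(\lambda)$ be the matrix by which $N_{w_0}(\lambda)$ acts on $V^{\otimes n}$. By exactness, $L(\lambda)$ is generic if and only if $C(\lambda)\ne0$. Let $\lambda$ be real, let $f,f'$ be supported on the open cell, and let $U_0\subset U$ be a large compact open subgroup. Then
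$$\int_{U_0}\langle uN_{w_0}f,f'\rangle\psi^{-1}(u)\,du=\langle C(\lambda)\mathcal Jf,\mathcal Jf'\rangle.$$
The integral over $U_0$ is a positive multiple of an orthogonal projection. So $C(\lambda)$ is Hermitian. By Lemma \ref{positive}, $C_n=C(\lambda_n)$ and $C_b^{\GL}=C(\rho_b)$ are positive semidefinite.

We treat \eqref{KR} as $R$- and $K$-matrices, as is done at tame places for general linear groups in \cite{BBB}. The computations are modelled on Markov traces and on the crossing relations of \cite{Sk}. Subscripts indicate tensor factors. We write $\tr_1$ and $(\cdot)^{\mathsf t}$ for the trace and the transpose in the first factor. By \eqref{KR}, $\tr_1(\mathrm{flip}\circ R(s))=\Gamma(1,s)$.

\begin{lem}\label{GL}
$C^{\GL}_b\ne0$ for $b\le k$.
\end{lem}

\begin{proof}
Let $X$ be the matrix which moves the last coordinate to the second place. Up to positive scalars,
$$C_b^{\GL}=C_{b-1}^{\GL}\circ\mathrm{flip}\circ R_{12}(\tfrac{b-1}k)\circ X,\qquad C^{\GL}_{b-1}=C^{\GL}_{b-2}X=X^*C^{\GL}_{b-2},$$
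where each $C^{\GL}$ acts on the last factors. So $\tr C_b^{\GL}$ is a positive multiple of $\Gamma(1,\frac{b-1}k)\tr(X^*C^{\GL}_{b-2}X)$. This is positive if $C^{\GL}_{b-1}\ne0$ and $2\le b\le k$.
\end{proof}

Let $\mathcal T_x$ be the operation $Z\mapsto\langle\iota(a)Z\iota(a)^{-1}\rangle_{1-2x}$ in the first factor. It multiplies $\iota(c)$ by $\Gamma(\eta_c^{-2},1-2x)$. Since $\iota(-1)$ is a scalar, it preserves Hermitian matrices for real $x$.

\begin{lem}\label{cross}
Let $s+s'=2x$, and let $Z$ act trivially on the second factor. Then
$$\big(\mathcal T_x(R_{21}(s')ZR_{12}(s))\big)^{\mathsf t}=R_{12}(s)^{\mathsf t}\,(\mathcal T_xZ)^{\mathsf t}\,R_{21}(s')^{\mathsf t},\qquad R_{12}(s)^{\mathsf t}R_{21}(1-s)^{\mathsf t}=1.$$
\end{lem}

\begin{proof}
The map $a\mapsto\iota(a)^{\mathsf t}\otimes\iota(a)^{-1}$ is a representation of $E^\times/\{\pm1\}$. So the second identity is Tate's functional equation.

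For the first, we may take $Z=\iota(c)$ and $s,s'>0$ with $s+s'<1$. Write $[a,b]=(a,b)^2$. The matrix $R_{21}(s')ZR_{12}(s)$ is a double integral of $\iota(b)^{-1}\iota(c)\iota(a)\otimes\iota(b)\iota(a)^{-1}$. For $a=bu$, this integrand equals
$$[b,cu]^{-1}\,\iota(c)\iota(u)\otimes\iota(u)^{-1}.$$
The integral over $b$ gives $[1+u,cu]\,|1+u|^{-2x}\,\Gamma([\cdot,cu]^{-1},2x)$, and $\mathcal T_x$ cancels the gamma factor.

The transpose of the right side is the double integral of $\iota(b)^{-1}(\mathcal T_xZ)\iota(a)\otimes\iota(a)^{-1}\iota(b)$. The same computation gives the same result, with $[1+u,c]$ in place of $[1+u,cu]$. These agree by the Steinberg relation.
\end{proof}

\begin{lem}\label{TK}
For $0<x<\frac12$, the matrix $\mathcal T_xK(x)$ is invertible, except possibly at $x=\frac12-\frac1{r'}$, where its inverse has at most a simple pole. If it is singular there, then $(1-2x)\mathcal T_xK(x)$ tends to a positive scalar as $x\to\frac12$.
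\end{lem}

\begin{proof}
We use Sweet's formula (see \cite{Sz}):
\begin{equation}\label{sweet}
\int\ol{\gamma_\psi(a)}\,\eta(a)|a|^s\psi(a)\frac{da}{|a|}=|2|^{\frac12-2s}\,\eta(-4)^{-1}\,\Gamma(\eta^{-1},\tfrac12-s)\,\Gamma(\eta^2,2s).
\end{equation}
It follows on writing the Weil index as a Gaussian integral and evaluating a beta integral.

Put $y=\frac12-x$. We have $\mathcal T_xK(x)=\avg_c\Gamma(\eta_c,x)\Gamma(\eta_c^{-2},2y)\iota(c)$. Conjugate by $\Sigma$ and apply \eqref{sigma} and \eqref{sweet}. Up to an invertible factor, we get the matrix $K(y)$ of the twist of $\iota$ by a Weil index, for a rescaled additive character.

If this twist is not a base point, then $r'$ is odd and it is a nontrivial quadratic twist of $\iota^0$. Its intertwining operator is then invertible for all real $y>0$ (\cite[Theorem 5.7]{Sz}). If it is a base point, the first assertion is Lemma \ref{planch}, and there is a simple pole at $y=0$. The residue is a positive multiple of $e=\tr K(\frac12)$. So $e\ne0$, and it remains to show that $e\ge0$.

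Only central elements have nonzero trace. For odd $r$, $e$ is therefore a positive multiple of $\Gamma(1,\frac12)=1$. For even $r$, it is a positive multiple of
$$\sum_{b\in E^\times/E^{\times2}}\Gamma((b,\cdot)_2,\tfrac12)\,\iota(b^k),\qquad\text{where }\ \Gamma((b,\cdot)_2,\tfrac12)=(\gamma_\psi(b)/\gamma_\psi(1))^{\pm1}.$$
If $k$ is odd, both factors are multiplicative up to $(b,b')_2$. The summand is then a character, so $e\ge0$. If $k$ is even, the summand is $\gamma_\psi(\beta)\gamma_\psi(\beta b)$. Since $\psi$ is adapted, the sum is $\sum_b\gamma_\psi(b)>0$.
\end{proof}

\begin{prop}\label{theta}
$C_n\ne0$ for $n\le n_0=\lfloor k/2\rfloor$.
\end{prop}

\begin{proof}
Note that $\frac12-\theta_n=\frac1{r'}+\frac{n_0-n}k$. Assume that $C_{n-1}\ne0$. Let $x$ range over $(\theta_{n-1},\frac12)$, where we put $\theta_0=0$. Up to a positive scalar, $C(x,\lambda_{n-1})$ is
$$\Phi(x)=(1\otimes C_{n-1})\,R_{21}(x+\theta_{n-1})\cdots R_{n1}(x+\theta_1)\,K_1(x)\,R_{1n}(x-\theta_1)\cdots R_{12}(x-\theta_{n-1}).$$
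The matrix $\Omega(x)=(\mathcal T_x\Phi(x))^{\mathsf t}$ is Hermitian. By Lemma \ref{cross}, it equals
$$(1\otimes C_{n-1})\,R_{12}(x-\theta_{n-1})^{\mathsf t}\cdots R_{1n}(x-\theta_1)^{\mathsf t}\,(\mathcal T_xK(x))^{\mathsf t}\,R_{n1}(x+\theta_1)^{\mathsf t}\cdots R_{21}(x+\theta_{n-1})^{\mathsf t}.$$
The transposed $R$-matrices are invertible, since their arguments lie in $(0,1)$. So $\Omega(x)$ is a nondegenerate form on $V\otimes\mathrm{Im}\,C_{n-1}$ whenever $\mathcal T_xK(x)$ is invertible. This proves the proposition, unless $n=n_0$ and $\mathcal T_xK(x)$ is singular at $\theta_n$.

In that case, Lemmas \ref{cross} and \ref{TK} show that $(1-2x)\Omega(x)$ tends to a positive multiple of $1\otimes C_{n-1}$ as $x\to\frac12$. So the form is positive definite on $(\theta_n,\frac12)$. Suppose that $\Phi(\theta_n)=0$. Then $\Omega(\theta_n)=0$. The derivative $\Omega'(\theta_n)$ is nondegenerate, because the inverse has a simple pole. So $\Omega(x)$ is negative definite on $(\theta_{n-1},\theta_n)$. As $\tr\Omega=\Gamma(1,1-2x)\tr\Phi$, we get $\tr\Phi(x)<0$ on this interval.

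But $\tr\Phi$ has a positive residue at $\theta_{n-1}$. For $n=1$ this is clear from \eqref{KR}. For $n>1$, write $C_{n-1}=C_{n-2}X=X^*C_{n-2}$, where $X$ is the matrix which inverts the first coordinate of $\lambda_{n-1}$. The residue of $R_{12}$ at $0$ is a positive multiple of the flip. Taking $\tr_1$ first, we find that the residue of $\tr\Phi$ is a positive multiple of
$$\Gamma(1,2\theta_{n-1})\tr(C_{n-1}X)=\Gamma(1,2\theta_{n-1})\tr(X^*C_{n-2}X)>0.$$
This contradiction shows that $\Phi(\theta_n)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localgen}]
The operators for roots with non-real $\langle\lambda,\alpha\rangle$ are invertible. Up to such factors, $C(\lambda)$ is the tensor product of the matrices of the twisted segments and of the real coordinates. The segments have length at most $k$. By Lemma \ref{GL}, we may assume that $\lambda$ is real.

Let $b=2k\theta_{n_0}+1$, which is $k$ or $k-1$. Let $\sigma$ be induced from $(\Theta_b^{\GL})^{\otimes N}\otimes\Theta_{n_0}$, and let $\nu$ be its dominant parameter. By Lemma \ref{GL} and Proposition \ref{theta}, $\sigma$ is generic.

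The analogue of $\sigma$ for $H$ is irreducible. Indeed, its Iwahori--Matsumoto dual is induced from Steinberg representations, and its parameter is $2N+1$ copies of the $b$-dimensional representation of $\SL_2$. So its $R$-group is trivial (\cite{Go}). By Lemma \ref{transfer}, $\sigma$ is a quotient of $I(\nu)$. Being unitary, it equals $L(\nu)$. Hence $C(\nu)\ne0$.

For large $N$, the multiset $\lambda$ is contained in $\nu$. By the cocycle relation, $C(\nu)$ then factors through $1\otimes C(\lambda)$. So $C(\lambda)\ne0$.
\end{proof}

\section{Non-vanishing of Certain Fourier Coefficients: Generic Case}

\subsection{Automorphic functions on $\SL_2$}
Let $D$ be an automorphic function of uniform moderate growth on $\SL_2(\BA)$, of any degree $d$. Suppose that its constant term is
$$D_B=\sum_yf_y+D'.$$
Here the sum is finite, $f_y$ has exponent $y$ relative to one or more base points, and $D'$ decreases rapidly in the cusp.

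For $\re y>0$, put $M^*(s)=(s-y)M(s)$ if $y=1/d$, and $M^*(s)=M(s)$ otherwise. It is holomorphic at $y$. It acts on functions of exponent $y$, since these are derivatives of sections at $s=y$.

\begin{lem}\label{sl2}
\begin{enumerate}
\item Let $S$ be a finite set of finite places, and let $\re y>0$ and $f_{-y}=0$. If $D'$ vanishes on $T(\BA)\SL_2(\BA^S)$, then so does $M^*f_y$.
\item Suppose that $D'=0$. If $y\ne0$ is imaginary and $f_y\ne0$, then $f_{-y}\ne0$. If $f_0\neq0$, its polynomial degree is odd.
\end{enumerate}
\end{lem}

\begin{proof}
This is the regularized Rankin--Selberg method of \cite{Za}. We may assume that $D$ is finite under the maximal compact subgroup. Let $A(s)$ be the Mellin transform along the center of $T$, against $|a|^{s-1}$ and over $|a|\le1$, of $\sum f_y$. It is rational in $s$, and its principal part at $-y$ determines $f_y$. Let $Z(s)$ be the full Mellin transform of $D'$, which converges for $\re s\gg0$.

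Integrate $D$ against a truncated Eisenstein series attached to a section $h$, and unfold. The result is the pairing of $h$ with
\begin{equation}\label{ms}
Z(s)+A(s)+M(s)A(-s),
\end{equation}
minus the integral of $D'\cdot(h+M(s)h)$ over the cusp. So \eqref{ms} continues meromorphically, with poles no worse than those of the Eisenstein series. In $\re s\ge0$, the only possible pole is a simple one at $1/d$.

In (1), $Z(s)$ vanishes at the given points and $A(s)$ is holomorphic at $y$. So $M^*(s)A(-s)$ is holomorphic at $y$ at those points, which is the assertion.

In (2), $A(s)+M(s)A(-s)$ is holomorphic on the imaginary axis. This gives the first claim. Since $M(0)=-1$, a pole of $A$ at $0$ has even order, which gives the second.
\end{proof}

\subsection{A local identity}
Take $m=n-1$ in Lemma \ref{ct}, at a finite place. Let $\CU$ be a small open subgroup of the $r$-th powers of units. For $\xi\in X_{U,\psi}$, let $\xi_\CU\in\FJ_{n-1}(X)_{P_1}$ be the genuine function on $T$ supported over $\CU$, with value $\xi$ on $h(\CU)$. This construction is natural in $X$.

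Let $X=\Ind_{P_1}^{G_n}\sigma$, where $\sigma$ is smooth with the single exponent $-x$ on $T$, and $\re x<\frac12$. Write $[\,\cdot\,]$ for the class in the Whittaker quotient of $\sigma$. Let $N_1$ be the unipotent radical of $P_1$, and $w$ the reflection in $2e_1$. By Rodier's heredity, every class in $X_{U,\psi}$ is represented by some $f$ supported on $P_1wN_1$, and
$$\mathcal J_1(f)=\int_{N_1}[f(wu)]\psi^{-1}(u)\,du$$
identifies $X_{U,\psi}$ with the Whittaker quotient of $\sigma$.

The first term of \eqref{cteq}, followed by the convergent intertwining integral of $\SL_2$, is the functional
$$\nu(f\otimes\phi)=\int_E\int_Y[f(l\,w\,x_{2e_1}(t))]\,\big(\ol\omega_\psi(w\,x_{2e_1}(t))\phi\big)(l_n)\,dl\,dt.$$
It factors through $\FJ_{n-1}(X)_{P_1}$.

\begin{lem}\label{nu}
$\nu(\xi_\CU)=\kappa\,\mathrm{vol}(\CU)\,\mathcal J_1(\xi)$ for a constant $\kappa\ne0$.
\end{lem}

\begin{proof}
Since $\nu$ is invariant under $h(\CU)$, we may shrink $\CU$. Represent $\xi$ by $f$ supported on the open cell. For $n=1$, take $\phi=1_\CU$; the formulas for $\omega_\psi$ give the result at once.

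Let $n>1$. Integrate $f$ against $\psi^{-1}$ over large compact open subgroups of the root groups of $e_1-e_2,\dots,e_1-e_n$, in this order, and call the result $f'$. Let $\phi$ have mass $1$ and very small support around $0$. Reversing the root exchanges of Lemma \ref{ct} shows that $\mathrm{vol}(\CU)f'\otimes\phi$ represents $\xi_\CU$, up to a fixed constant.

The function $f'(w\,\cdot)$ has compact support in $N_1$, and on this support the Weil factor in $\nu$ is constant. So $\nu(f'\otimes\phi)$ is a constant times the integral of $[f'(wu)]$ over the roots $2e_1$ and $e_1+e_i$. Together with the roots $e_1-e_i$, these make up $N_1$.
\end{proof}

\subsection{Leading exponents}
Descents need not be irreducible, and may have cuspidal parts. We therefore keep track only of their constant terms.

\begin{defn}\label{lead}
Let $\lambda$ be admissible. An automorphic space $\CV$ has {\bf leading exponent} $\lambda$ if the following hold.
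\begin{enumerate}
\item[(a)] Its constant terms along each $P_j$ have finitely many exponents and bounded polynomial degree, and $-\lambda$ occurs for $j=n$.
\item[(b)] If $(\mu_1,\dots,\mu_j)$ occurs and $\re\mu_i=-\re x_i$ for $i<j$, then $\re\mu_j\ge-\re x_j$.
\item[(c)] If in addition $\re\mu_j=-\re x_j<0$, then $-\mu$ is contained in the multiset $\lambda$, and the degree in $\log|a_j|$ is less than the multiplicity of $-\mu_j$ in $\lambda$.
\end{enumerate}
\end{defn}

By Proposition \ref{exist}, $\Pi(\ul p)$ has leading exponent $\lambda(\ul p)$. For the bound on the degree, use the infinitesimal character at a complex place. It shows that the normalized constant terms are killed by $\prod_i(\partial_j^2-x_i^2)$, where $\partial_j$ is the derivative in $\log|a_j|$.

\begin{thm}\label{globalgen}
Suppose that $\CV$ satisfies (a) and (b), that $\re x_1<\frac12$, and that $\psi$ is adapted. Then $\CV$ is globally $\psi$-generic.
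\end{thm}

\begin{proof}
Choose $\varphi_0\in\CV$ whose component of exponent $-\lambda$ is nonzero at the identity. Let $S$ be a finite set of finite places, outside which $2k$ is a unit and $\iota,\psi,\varphi_0$ are unramified. Let $\CV^0$ be the space of vectors which are spherical at the finite places outside $S$.

Call $\varphi\in\CV^0$ {\bf null} if its Whittaker function vanishes on $G_n(\BA^S)$. This depends only on its class $\xi$ in $\CV^0_{U(F_S),\psi}$. Take the component of exponent $-x_1$ of $\varphi_{P_1}$, and apply $\mathcal J_1$ at the places of $S$. For each $t\in T(\BA)$ this gives a class $\xi_t$ of automorphic functions on $G_{n-1}$.

\medskip
\noindent\emph{Claim. If $\xi$ is null, then every $\xi_t$ is null.}
\medskip

For $g\in G_n(\BA^S)$, let $Q(t,g)$ be the Whittaker coefficient of $(g\xi)_t$ at the identity. Take $g\in G_{n-1}(\BA_f^S)G_n(F_\infty)$. Take a Schwartz function $\phi^S$ which is standard at the finite places. Let $D$ be the descent to $\SL_2$ formed from a lift of $\xi_\CU$ at $S$, translated by $g$, and from $\phi^S$. It is spherical at the finite places outside $S$.

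Decompose $D_B$ by \eqref{cteq}. Since $\xi$ is null, the second term vanishes on $T(\BA)\SL_2(\BA^S)$. By (b), all exponents of the first term have positive real part. So Lemma \ref{sl2}(1) applies with $y=\frac12-x_1$.

The part of $M^*$ outside $S$ is injective on our functions. At the finite places it is the scalar $\zeta^S(r's)/\zeta^S(1+r's)$, with its pole removed. This is nonzero at $y$, because $r'y$ is a positive integer or has generic imaginary part. At the complex places the operator is bijective, because $0<\re y<1$.

Hence the intertwining integral over $F_S$ of $f_y$ vanishes on $T(\BA)$. By Lemma \ref{nu},
$$\int_{Y(\BA^S)}Q(t,lg)\,\phi^S(l_n)\,dl=0\qquad\text{for all }t\in T(\BA).$$
The archimedean data are arbitrary, so root exchange removes the archimedean integral.

Now let $g=a$ lie in the torus of $G_{n-1}(\BA_f^S)$. Then $Q(t,a)=0$ unless $a$ is dominant, and dominant elements are integral. For dominant $a$, write $la=al'$. The integral $l'$ contribute a positive multiple of $Q(t,a)$. By the Iwasawa decomposition, every other $l'$ contributes a multiple of some $Q(t',aa')$ with $|\det a'|>1$. Induction on the norm of the ideal $(\det a)$ gives $Q(t,a)=0$ for all $t$ and $a$. Since $\varphi$ is spherical and the archimedean translate is arbitrary, the claim follows.

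The classes $\xi_t$ belong to a space satisfying (a) and (b) for $(x_2,\dots,x_n)$, so the claim can be iterated. Let $\beta(\varphi)$ be the restriction to $G_n(F_S)$ of the component of exponent $-\lambda$. It lies in a representation induced from the Borel subgroup. We conclude that, for null $\varphi$, the full Jacquet integral of $\beta(\varphi)$ is zero.

If $\CV$ were not generic, every vector of $\CV^0$ would be null. Then $\beta(\CV^0)$ would be a nonzero module with zero Whittaker quotient. But an irreducible submodule of it embeds in $\otimes_{v\in S}I_v(-\lambda)$, and so is $\otimes_{v\in S}L_v(\lambda)$. This contradicts Theorem \ref{localgen}.
\end{proof}

\section{Proofs of the main results}

\subsection{Descent of the leading exponent}
For admissible $\lambda$, let $j_0$ and $j_1$ be the numbers of coordinates with real part greater than $\frac12$ and equal to $\frac12$. Put $n'=j_0+\lfloor j_1/2\rfloor$ and $m=n-n'$.

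\begin{prop}\label{descent}
Let $\CV$ have leading exponent $\lambda$, with $\re x_n<\frac12$, and let $\psi$ be adapted. Suppose that $\FJ_{m'}(\CV)=0$ for all $m'>m$. Then $\FJ_m(\CV)$ is nonzero and has a leading exponent $\lambda'$, with $\re x_i'=\re x_i-\frac12$ for $i\le n'$.
\end{prop}

\begin{proof}
Consider sequences $\mu=(\mu_1,\dots,\mu_j)$ with $j_0\le j\le j_0+j_1$ and $\re\mu_i=-\re x_i$. Call $\mu$ {\bf good} if the $\mu$-component of the constant term of $\CV$ is $\psi$-generic on $G_{n-j}$. By Theorem \ref{globalgen}, $(-x_1,\dots,-x_{j_0+j_1})$ is good. Take a good $\mu$ of minimal length $j$. The vanishing hypothesis gives $j\ge n'$. We show that $j\le n'$, and may assume that $j>j_0$.

Consider the Whittaker coefficient on $G_{n-j}$ of the constant term along $P_j$. For $j_0<i<j$, it is the constant term of an automorphic function on the $\SL_2$ of the root $e_i-e_{i+1}$. For the root $2e_j$, take the component of exponent $(\mu_1,\dots,\mu_{j-1})$ and apply $\FJ_{n-j}$. By minimality, the second term of \eqref{cteq} vanishes. So Lemma \ref{sl2}(2) applies to each of these roots, with $y=\mu_j+\frac12$ for the long one.

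It follows that $\mu$ remains good when its last $j-j_0$ entries are permuted, and when $\mu_j$ is replaced by $-1-\mu_j$. The non-real coordinates of $\lambda$ with real part $\frac12$ come in pairs $\frac12\pm\sqrt{-1}\,t$, each with multiplicity one. If both members of a pair occurred in $-\mu$, these operations would produce a repeated entry, contrary to (c). So at most one member of each pair occurs.

Let $\ell$ be the multiplicity of $\frac12$ in $\lambda$. Arrange that the entries $-\frac12$ of $\mu$ are the last $e$, and suppose that $e>0$. The Whittaker coefficients of the $\mu$-component give polynomials in $X_i=\log|a_i|$, for $j-e<i\le j$. Let $P\ne0$ be the top homogeneous part of one whose total degree is maximal, over all vectors.

For each of the above roots involving only these variables, expand in the variables fixed by its reflection, and apply Lemma \ref{sl2}(2) to each coefficient. A monomial of $P$ has the highest possible degree in its coefficient, by maximality. So $P$ is odd under each of these reflections. For the long root we also use the vanishing criterion of Lemma \ref{ct}, to remove the integral over $Y$.

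Thus $P$ is alternating, and odd in each variable. Its monomials have distinct odd exponents, so its degree in $X_j$ is at least $2e-1$. By (c), $2e-1<\ell$. Hence $e\le\lfloor\ell/2\rfloor$.

Together these give $j\le n'$. So $j=n'$, and exactly one member of each non-real pair occurs. Put $\lambda'=-\mu-\frac12$. It is admissible in degree $r'$: we have $\frac1r-\frac12\equiv\frac1{r'}$ modulo $\frac1k\BZ$, and each twisted segment is shortened by $k$ or disappears. By the remark after Lemma \ref{ct}, $-\lambda'$ is an exponent of $\FJ_m(\CV)$. The other conditions of Definition \ref{lead} are inherited, because every coordinate of real part greater than $\frac12$ is retained.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}
This uses only Sections 2 and 3, so $r\ge1$ is arbitrary. Let $\ul d$ carry a nonzero coefficient of $\pi$. Suppose that $d_t>1$ and that $d_1+\dots+d_t$ is even. Then Propositions \ref{composite} and \ref{vanish} give \eqref{eta} at $t$.

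If $d_t>1$ and the sum is odd, then $d_t=d_{t+1}$, and the sums at $t\pm1$ are even. The right side of \eqref{eta} is concave in $t$, so the inequality holds at $t$ too. Finally, the right side increases by at least $1$ at each step until it reaches $2n+1$. This covers the parts equal to $1$. Hence $\ul d\le\eta_r(\ul p)$.\qed

\subsection{The completion of the proof of Theorem \ref{main}}
Write $g(t)=g_{tk}(\ul p)$ and $n_t=\lfloor g(t)/2\rfloor$, so that $n_t=n$ for $t=0$. Put $m_t=n_{t-1}-n_t$. Counting the coordinates of $\lambda(\ul p)$ gives, for $t\ge1$,
$$n_t=\#\{i:\re x_i>\tfrac t2\}+\big\lfloor\tfrac12\#\{i:\re x_i=\tfrac t2\}\big\rfloor.$$
Since $k\ge2$, we also have $\re x_{n_t}-\frac t2<\frac12$ whenever $n_t>0$.

Put $\CV_0=\Pi(\ul p)$ and $\CV_t=\FJ_{m_t}(\CV_{t-1})$, using an adapted character at each step, until $n_t=0$. For odd $k$, the list in Section 2.1 allows us to take consecutive characters mutually inverse.

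By Proposition \ref{vanish}, all descents of $\CV_{t-1}$ of depth greater than $2m_t$ vanish. By Proposition \ref{descent} and induction, $\CV_t$ has a leading exponent with real parts $\re x_i-\frac t2$ for $i\le n_t$. So the full descent of depths $(2m_1,2m_2,\dots)$ is nonzero.

Let $\epsilon_t\in\{0,1\}$ be the parity of $g(t)$, and put $a_t=g(t-1)-g(t)$. The $a_t$ are non-increasing, and
$$2m_t=a_t+\epsilon_t-\epsilon_{t-1}.$$
So $m_t<m_{t+1}$ only when $a_t=a_{t+1}$ and $(\epsilon_{t-1},\epsilon_t,\epsilon_{t+1})=(1,0,1)$. In that case $k$ and $a_t$ are odd, and the two depths are $a_t-1$ and $a_t+1$.

Replace each such pair by $(a_t,a_t)$. This amounts to changing $\epsilon_t$ to $1$, and creates no new ascent. We obtain a symplectic partition $\ul d$ with $\ul d^\flat=(2m_1,2m_2,\dots)$. By Proposition \ref{composite}, $\Pi(\ul p)$ has a nonzero coefficient attached to $\ul d$.

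The $t$-th partial sum of $\ul d$ is at least $2n-2n_t$, which is the largest even number allowed by \eqref{eta}. So it is at least the $t$-th partial sum of $\eta_r(\ul p)$ whenever the latter is even. By concavity, as in Section 7.2, the same holds for the other $t$. Thus $\ul d\ge\eta_r(\ul p)$. Theorem \ref{upper} now gives $\ul d=\eta_r(\ul p)$ and
$$\mathfrak p^m(\Pi(\ul p))=\{\eta_r(\ul p)\}.$$
The remaining assertions are in Proposition \ref{exist}.\qed

\end{document}
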